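\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Admissible integral structures]{Admissible integral structures in locally analytic representations of $GL_2(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\Qp$. We prove that Emerton's necessary condition for the existence of an integral structure is also sufficient, for all finite length locally analytic representations of $GL_2(F)$ with a central character whose constituents are infinite dimensional, and are locally algebraic or subquotients of principal series. The integral structure can always be chosen admissible. Thus the irreducible representations in the Breuil-Schneider conjecture for $GL_2(F)$ have admissible unitary completions, and Breuil's representation $\Pi(D)$ has one exactly when $D$ is weakly admissible.
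\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

Let $F$ be a finite extension of $\Qp$, with uniformizer $\pi$ and residue field of $q$ elements. Let $G=GL_2(F)$ and let $Z$ be its center. Coefficients are taken in a large finite extension $E$ of $\Qp$, with ring of integers $\cO$ and uniformizer $\varpi$, and $\Sigma$ denotes the set of the $[F:\Qp]$ embeddings of $F$ in $E$. \emph{Locally analytic} will mean locally $\Qp$-analytic, on a space of compact type. Subrepresentations are closed, and irreducibility is topological.

An \emph{integral structure} in a locally analytic representation $V$ of $G$ is an open $\cO[G]$-submodule $V^0$ containing no $E$-line, in other words the unit ball of a continuous invariant norm. It is \emph{admissible} if the smooth representation $V^0/\varpi V^0$ is admissible. These are the integral structures whose completions belong to the $p$-adic local Langlands programme. Put
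\[
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad t=\begin{pmatrix}\pi&0\\0&1\end{pmatrix},\qquad N_0=n(\cO_F),\qquad U=\sum_{b\in\cO_F/\pi}n(b)t.
\]
The operator $U$ acts on $V^{N_0}$ and does not increase an invariant norm. Hence, if $V$ has a central character and an integral structure, it satisfies \emph{Emerton's condition} (cf. [E05], Lemma 1.6): the central character is unitary, and the eigenvalues of $U$ on finite dimensional $U$-stable subspaces of $V^{N_0}$ have absolute value at most 1. The basic problem is to decide when this condition suffices.

For infinite dimensional irreducible locally algebraic $V$, sufficiency is predicted by the Breuil-Schneider conjecture [BS07]. The supercuspidal and special cases are known ([V08], [So13]). For principal series and general $F$, local methods have treated the smooth tamely ramified case ([V08], [KdS12]) and the unramified case under restrictions on the weights ([dI13], [AKdS13], [A17]); see [GP26] for a recent account. They produce finitely generated integral structures, and Assaf, Kazhdan and de Shalit point out that the existence of admissible ones is a further problem ([AKdS13], \S1.1). Patching solves it for odd $p$ when $V$ comes from an automorphic component of a local deformation ring ([CEGGPS16], [Py18]). Pa\v{s}k\={u}nas [P10] constructed admissible completions locally, but could prescribe the smooth part of $V$ only up to its Bernstein component.

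Less is known when $V$ is not locally algebraic. For $F=\Qp$ the principal series are understood through $(\varphi,\Gamma)$-modules ([BB10], [C10]). For general $F$, Breuil [Br12] attached to a filtered $\varphi$-module $D$ of rank two a representation $\Pi(D)$, usually reducible, and proved that $D$ is weakly admissible if $\Pi(D)$ has an integral structure. De Ieso [dI11] described universal unitary completions of certain locally analytic principal series explicitly, as quotients of spaces of $C^r$ functions. The description does not show that they are non-zero.

\subsection{The main result}

Let $\chi,\eta:F^\times\to E^\times$ be continuous characters. The principal series $I(\chi,\eta)$ is the space of locally analytic functions $f$ on $F^2-\{0\}$ satisfying $f(zv)=\eta(z)f(v)$ for $z\in F^\times$, with the action $(gf)(v)=\chi(\det g)f(vg)$. We usually identify $f$ with the function $\phi(x)=f(1,x)$ on $F$. Then
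\begin{equation}\label{action}
\left(\begin{pmatrix}a&b\\c&d\end{pmatrix}\phi\right)(x)=\chi(ad-bc)\,\eta(a+cx)\,\phi\left(\frac{b+dx}{a+cx}\right).
\end{equation}
The support of $f$ is a subset of $\mathbb{P}^1(F)=F\cup\{\infty\}$.

Define the weights $k_\sigma\in E$ by $\eta(x)=\prod_{\sigma\in\Sigma}\sigma(x)^{k_\sigma}$ for $x$ near 1, and write $\partial_\sigma=\partial/\partial\sigma(x)$. If $k_\sigma\in\mathbb{Z}_{\ge0}$, then $\partial_\sigma^{k_\sigma+1}$ intertwines $I(\chi,\eta)$ with $I(\chi\sigma^{k_\sigma+1},\eta\sigma^{-2k_\sigma-2})$. Let $V(\chi,\eta)\subset I(\chi,\eta)$ be the common kernel of these operators, for all such $\sigma$. We call $\eta$ \emph{dominant} if every $k_\sigma\in\mathbb{Z}_{\ge0}$. In that case $\eta=\eta_{sm}\prod\sigma^{k_\sigma}$ with $\eta_{sm}$ smooth. Put
\begin{equation}
\lambda=\chi(\pi)\eta(\pi),\qquad\text{and, for dominant }\eta,\qquad \mu=q\lambda/\eta_{sm}(\pi).
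\end{equation}

We shall consider irreducible representations of two types:
\begin{itemize}
\item[(a)] the representations $V(\chi,\eta)$ which are irreducible;
\item[(b)] $\tau\otimes\vartheta$, where $\tau$ is an irreducible algebraic representation of $\mathrm{Res}_{F/\Qp}GL_2$, twisted by a continuous character, and $\vartheta$ is Steinberg or supercuspidal.
\end{itemize}
Enlarging $E$, we take a supercuspidal $\vartheta$ to be compactly induced from a finite dimensional representation of an open subgroup which is compact modulo $Z$ ([BH06], \S15). The two types cover all the infinite dimensional absolutely irreducible locally algebraic representations. They also cover all the infinite dimensional irreducible subquotients of principal series; in particular, $V(\chi,\eta)$ is irreducible whenever $\eta$ is not dominant ([Sc10], [Br12]).

\begin{theorem}\label{main}
Let $V$ be an admissible locally analytic representation of $G$ of finite length, with a central character $\omega$, whose irreducible constituents are of type (a) or (b). The following are equivalent.
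\begin{enumerate}
\item $V$ has an integral structure.
\item $V$ satisfies Emerton's condition.
\item The character $\omega$ is unitary, and every irreducible subrepresentation $V(\chi,\eta)$ of $V$ satisfies $|\lambda|\le1$ and, if $\eta$ is dominant, $|\mu|\le1$.
\item $V$ injects, continuously and $G$-equivariantly, into an admissible unitary Banach representation. In particular, $V$ has an admissible integral structure.
\end{enumerate}
\end{theorem}

Nothing is assumed about $p$, $F$, the weights or the ramification, and only the socle of $V$ matters. For an irreducible locally algebraic principal series, (3) is the pair of Breuil-Schneider conditions ([AKdS13], (1.7)) in another normalization. We therefore obtain the conjecture for irreducible representations in a strong form, together with its locally analytic counterpart.

\begin{corollary}
An infinite dimensional absolutely irreducible locally algebraic representation of $G$ which satisfies the Breuil-Schneider conditions has an admissible integral structure. If $\eta$ is not dominant, $V(\chi,\eta)$ has an admissible integral structure if and only if $\chi^2\eta$ is unitary and $|\lambda|\le1$.
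\end{corollary}

The reducible case gives the converse of Breuil's result (see Section 5).

\begin{corollary}\label{PiD}
Let $D$ be a filtered $\varphi$-module of rank two over $F$, with distinct Hodge-Tate weights at every embedding, and with Frobenius eigenvalues whose ratio is not $1$ or $q^{\pm1}$. Then $\Pi(D)$ has an integral structure if and only if $D$ is weakly admissible, and in this case it has an admissible one.
\end{corollary}

Finite dimensional constituents have to be excluded from the theorem: a suitable twist of $Sym^k$, $k>0$, satisfies (2) but not (1). We do not claim that our completions are irreducible, and we do not attach Galois representations to them. The method says nothing about $GL_n$ for $n\ge3$.

\subsection{An outline of the proof}

Fix a torsion-free cocompact arithmetic subgroup $\Gamma\subset SL_2(F)$, as in \S2.1. It is a free group. By a \emph{unitary $\Gamma$-module} we mean a finite dimensional representation of $\Gamma$ over $E$ which preserves an $\cO$-lattice. Such a module need not have any arithmetic meaning, and since $\Gamma$ is free, these modules move in large families. The heart of the paper is the following statement.

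\begin{theorem}\label{precise}
Let $V$ be as in Theorem \ref{main}, and assume (3). For every irreducible subrepresentation $V_1\subset V$ there exist a unitary $\Gamma$-module $W$ and a continuous $\Gamma$-homomorphism $\ell:V\to W$ which is non-zero on $V_1$.
\end{theorem}

\begin{proposition}
Theorem \ref{precise} implies Theorem \ref{main}.
\end{proposition}

\begin{proof}
The implications $(4)\Rightarrow(1)\Rightarrow(2)$ are clear, and $(2)\Rightarrow(3)$ is Lemma \ref{eigen} below. Assume (3). For a unitary $\Gamma$-module $W$, let $\mathcal{C}(W)$ be the space of continuous $\Phi:G\to W$ satisfying $\Phi(\gamma zg)=\omega(z)\gamma\Phi(g)$ for $\gamma\in\Gamma$ and $z\in Z$. With the sup norm and right translation it is a unitary Banach representation. Let $K=GL_2(\cO_F)$. As $\Gamma Z\backslash G/K$ is finite, $\mathcal{C}(W)$ embeds isometrically and $K$-equivariantly in a finite sum of copies of $C(K,E)$, so it is admissible.

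A continuous $\Gamma$-homomorphism $\ell:V\to W$ defines a $G$-homomorphism $V\to\mathcal{C}(W)$, taking $v$ to $g\mapsto\ell(gv)$. It is continuous by the Banach-Steinhaus theorem, since $V$ is barrelled and $\Gamma Z\backslash G$ is compact. Choose $(W,\ell)$ for which its kernel has minimal length. If the kernel contained an irreducible $V_1$, we could make it smaller by adding to $(W,\ell)$ the pair given by Theorem \ref{precise}. The map is therefore injective, and the preimage of the unit ball is an admissible integral structure.
\end{proof}

The proof of Theorem \ref{precise} has three steps. We first show that a square matrix over the completed group algebra $E\langle\Gamma\rangle$ is invertible as soon as it is invertible on every unitary $\Gamma$-module (Proposition \ref{invert}). A determinant without zeros on the space of representations of $\Gamma$ has constant absolute value. Evaluation in a division algebra converts this into a bound on the inverse matrix which is independent of the dimension, and such a bound passes to infinite dimensional representations.

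Next, a principal series is the cokernel of an operator $1-S$ on the tree, where $S$ has compact coefficients. If it had no non-zero map to a unitary $\Gamma$-module, the first step would make $1-S$ invertible on the space of sections which tend to 0 at infinity. Emerton's inequalities are exactly what prevents this (Proposition \ref{notinv}).

Finally, the obstruction to extending $\ell$ from $V_1$ to $V$ comes from the first homology of $\Gamma$ with coefficients in $V/V_1$. We prove that this homology vanishes after a generic twist (Proposition \ref{vanish}), and remove the obstruction by thickening $W$ in a generic direction. Only here do we need $\Gamma$ to be arithmetic.

Several ingredients are borrowed. Invariant norms were obtained from functions on $\Gamma\backslash G$ by Sorensen [So13], among others. The presentation by $1-S$, and the use of compactness in the homology of $\Gamma$, follow Kohlhaase and Schraen [KS12]. Lemma \ref{division} is a $p$-adic form of the regularity lemma of [IQS17], which goes back to Amitsur's generic division algebra. Lemma \ref{hall} is a linear form of an argument of M. Hall [H49]. Lemma \ref{cycles} is modelled on the theory of general representations of quivers [CB96].

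\section{Preliminary results}

\subsection{Arithmetic groups}

Choose a totally real field having $F$ as its completion at a place $v$, and a totally definite quaternion algebra $\mathcal{Q}$ over it, split at $v$. The elements of norm 1 in an order of $\mathcal{Q}$ over the $\{v\}$-integers form a discrete cocompact subgroup of $SL_2(F)$. By an \emph{arithmetic group} we mean a torsion-free subgroup of $SL_2(F)$ commensurable with this one. Such groups exist. The group $\mathcal{Q}^\times$ is dense in $G$ and permutes them by conjugation. An arithmetic group $\Gamma$ acts freely on the Bruhat-Tits tree with finite quotient, so it is free on finitely many generators $s_1,\dots,s_r$ ([Se80], II.1.5).

For a $\Gamma$-module $Y$, the groups $H_1(\Gamma,Y)$ and $H_0(\Gamma,Y)$ are the kernel and the cokernel of
\begin{equation}\label{bar}
Y^r\to Y,\qquad (y_i)\mapsto\sum(s_i-1)y_i,
\end{equation}
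and the higher homology vanishes. All our homology is that of abstract groups. If $W$ is finite dimensional, the dual of $H_0(\Gamma,V\otimes W)$ is $Hom_\Gamma(V,W^*)$.

\begin{lemma}\label{cont}
If $V$ is locally analytic, and $W$ and $H_0(\Gamma,V\otimes W)$ are finite dimensional, then every $\Gamma$-homomorphism $V\to W^*$ is continuous.
\end{lemma}

\begin{proof}
Put $Y=V\otimes W$. Adding a finite dimensional complement to the image of \eqref{bar}, we get a continuous surjection $Y^r\oplus E^h\to Y$ between spaces of compact type. It is open by the open mapping theorem ([S02], \S8). A linear form on $Y$ which kills the image of \eqref{bar} has continuous pull-back, hence is continuous.
\end{proof}

\subsection{Generic representations of a free group}

Let $A=E\langle\Gamma\rangle$ be the Banach algebra of sums $\sum a_\gamma\gamma$ with $a_\gamma\to0$, under the sup norm. If $M$ is a matrix over $A$, and $\Gamma$ acts isometrically on a Banach space $Y$, we write $M(Y)$ for the resulting operator.

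Every unitary $\Gamma$-module of dimension $m$ is given by a point of $\cR_m=GL_m(\cO)^r$. Let $R_m$ be the affinoid algebra obtained from the coordinate ring of $GL_m^r$ over $\cO$ by completing $\varpi$-adically and inverting $p$. It carries the universal representation, on which $M$ defines a matrix $M^{(m)}$ over $R_m$. Since $GL_m^r$ is integral modulo $\varpi$, the norm of $R_m$ is multiplicative. In particular $R_m$ is a noetherian domain, and injects into its completion at any point of $\cR_m$. A non-zero element of $R_m$ therefore cannot vanish on a non-empty open subset of $\cR_m$.

\begin{lemma}\label{division}
Let $0\ne P\in R_m$. There exist a complete discrete valuation ring $\cO'\supset\cO$ with uniformizer $\varpi$, and a representation $\rho:\Gamma\to GL_m(\cO')$, such that $|P(\rho)|=\|P\|$ and, for every matrix $M$ over $A$, each non-zero elementary divisor of $M(\rho)$ has multiplicity divisible by $m$.
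\end{lemma}

\begin{proof}
Let $\cO_m/\cO$ be unramified of degree $m$, with Frobenius $\varphi$, and let $\kappa_m/\kappa$ be the residue field extension. Let $\cO'$ be the $\varpi$-adic completion of $\cO_m((z))$, and put
\[
\cD=\bigoplus_{i=0}^{m-1}\theta^i\cO',\qquad\theta^m=z,\qquad a\theta=\theta\varphi(a).
\]
The ring $\bar\cD=\cD/\varpi$ is a skew field of twisted Laurent series in $\theta$, central of degree $m$ over $\kappa((z))$. Hence every non-zero element of $\cD$ is a unit times a power of $\varpi$, and row and column operations bring any matrix over $\cD[1/p]$ to a diagonal one whose non-zero entries are powers of $\varpi$. Left multiplication gives $\iota:\cD\to M_m(\cO')$. If $\rho$ factors through $\iota(\cD^\times)$, the assertion on elementary divisors follows.

Modulo $\varpi$, the map $\iota$ identifies $\bar\cD\otimes_{\kappa((z))}\kappa_m((z))$ with $M_m(\kappa_m((z)))$. As $\kappa((z))$ is infinite, $(\bar\cD^\times)^r$ is Zariski dense in $GL_m^r$. Normalize $\|P\|=1$, choose a point of $(\bar\cD^\times)^r$ at which $P\bmod\varpi$ does not vanish, and lift it to $(\cD^\times)^r$. This defines $\rho$.
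\end{proof}

\begin{corollary}\label{rank}
Let $M$ be a matrix over $A$. The rank of $M(W)$ is a lower semicontinuous function of $W\in\cR_m$. Its maximum is attained on a dense open set, and is divisible by $m$.
\end{corollary}

\begin{proof}
The maximum is the rank of $M^{(m)}$. Apply the lemma to a non-zero minor of the largest size.
\end{proof}

\subsection{A criterion for invertibility}

\begin{lemma}\label{hall}
Let $\Gamma$ act isometrically on a Banach space $Y$ whose norm takes values in $|E|$. Let $y\in Y^e$, $M\in M_e(A)$ and $\epsilon>0$. There exist a finite dimensional subspace $W\subset Y$ containing the components $y_j$ of $y$, and an isometric action of $\Gamma$ on $W$, such that $\|M(W)y-M(Y)y\|\le\epsilon$.
\end{lemma}

\begin{proof}
Let $W$ be spanned by the $\gamma y_j$, for the words $\gamma$ of length at most $L$. The generator $s_i$ maps $W\cap s_i^{-1}W$ isometrically onto $s_iW\cap W$. The unit balls of these two subspaces are direct summands of equal rank in the unit ball of $W$. The map thus extends to an isometry $\rho(s_i)$ of $W$, and these define an action $\rho$ of the free group $\Gamma$. By induction on the length, $\rho(\gamma)y_j=\gamma y_j$ for words of length at most $L$. Now take $L$ so large that the coefficients of longer words in $M$ contribute at most $\epsilon$.
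\end{proof}

\begin{proposition}\label{invert}
Let $M\in M_e(A)$. If $M(W)$ is invertible for every unitary $\Gamma$-module $W$, then $M\in GL_e(A)$.
\end{proposition}

\begin{proof}
We may assume that $\|M\|\le1$. Put $\Delta_m=\det M^{(m)}\in R_m$. A maximal ideal of $R_m$ gives a unitary representation over a finite extension of $E$, which we may regard as one over $E$. Thus $\Delta_m$ has no zeros, and is a unit. As $\|\Delta_m\|\,\|\Delta_m^{-1}\|=1$, we have $|\Delta_m(\rho)|=\|\Delta_m\|$ at every integral point $\rho$, over any complete extension of $E$. Evaluating at the trivial representation we find that this constant is $\delta^m$, where $\delta>0$ does not depend on $m$.

Let $P\in R_m$ be a non-zero entry of the inverse of $M^{(m)}$, and take $\rho$ as in Lemma \ref{division}. The elementary divisors of $M(\rho)$ are integral, each of them occurs at least $m$ times, and their product has absolute value $\delta^m$. Each of them therefore has absolute value at least $\delta$, and $\|P\|=|P(\rho)|\le\delta^{-1}$. We conclude that
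\begin{equation}\label{uniform}
\|M(W)^{-1}\|\le\delta^{-1}\qquad\text{for all }m\text{ and all }W\in\cR_m.
\end{equation}

Let $Y$ be the quotient of $A^e$ by the closure of the left $A$-module spanned by the rows of $M$. The images $y_j$ of the standard basis satisfy $M(Y)y=0$. By Lemma \ref{hall} and \eqref{uniform}, $\|y\|\le\epsilon/\delta$ for every $\epsilon>0$, so $Y=0$. Hence $\|M'M-1\|<1$ for some $M'$, and $M$ has a left inverse $M''$. The matrix $1-MM''$ vanishes on every unitary $\Gamma$-module. By Lemma \ref{hall}, applied to $Y=A$, it is zero.
\end{proof}

\section{The irreducible case}

In \S\S3.1--3.3, $V=V(\chi,\eta)$, and the central character $\chi^2\eta$ is unitary. By \eqref{action},
\[
(n(b)\phi)(x)=\phi(x+b),\qquad (t\phi)(x)=\lambda\phi(x/\pi).
\]
We write $1_C$ for the characteristic function of a set $C$.

\subsection{The eigenvalues $\lambda$ and $\mu$}

\begin{lemma}\label{eigen}
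If $V$ satisfies Emerton's condition, then $|\lambda|\le1$ and, if $\eta$ is dominant, $|\mu|\le1$.
\end{lemma}

\begin{proof}
We have $U1_{\cO_F}=\lambda1_{\cO_F}$. If $\eta$ is dominant, let $\phi$ be equal to $\eta_{sm}$ outside $\pi^{-j}\cO_F$ and to 0 on it. For large $j$, $\phi\in V^{N_0}$, and $U\phi-\mu\phi$ lies in the space $V'$ of $\cO_F$-periodic functions supported on $\pi^{-j}\cO_F$. This space is finite dimensional and $U$-stable, so $\mu$ is an eigenvalue of $U$ on $V'\oplus E\phi$.
\end{proof}

Suppose that $\phi\in V$ is locally constant on $F$. The function $f(u,1)=\eta(u)\phi(1/u)$ is analytic near $u=0$, and is an eigenfunction of $\sigma(u)\,\partial/\partial\sigma(u)$ with eigenvalue $k_\sigma$. Its Taylor series must then be a multiple of $\prod\sigma(u)^{k_\sigma}$. If $\eta$ is not dominant, it follows that $\phi$ vanishes near $\infty$. If $\eta$ is dominant, it follows that
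\begin{equation}\label{germ}
\phi(x)=c(\phi)\eta_{sm}(x)\ \text{ near }\infty,\qquad c(n(b)\phi)=c(\phi),\qquad c(t\phi)=q^{-1}\mu\, c(\phi),
\end{equation}
where $c$, a Taylor coefficient, is a continuous linear form on $V$.

\subsection{A presentation on the tree}

A \emph{ball} is a $G$-translate of $B_0=\cO_F\subset\mathbb{P}^1(F)$. It is either an \emph{affine} ball $a+\pi^j\cO_F$, or the complement $C^c$ of an affine ball $C$. Balls correspond to oriented edges of the tree. A ball is the disjoint union of the $q$ maximal balls properly contained in it, which we call its \emph{children}. The \emph{parents} of $B$ are the complements of the children of $B^c$. An affine ball $C$ has one affine parent $C^+$, and its other parents contain $\infty$.

Fix $\nu\ge1$ so large that $\eta(1+\pi^\nu y)$, $y\in\cO_F$, is given by an element of the Tate algebra $\cO\langle\sigma(y):\sigma\in\Sigma\rangle$. Let $\cA(B_0)$ consist of the $\phi\in V$ supported on $B_0$ such that $\phi(a+\pi^\nu y)\in E\langle\sigma(y):\sigma\in\Sigma\rangle$ for every $a\in\cO_F$. It is a Banach space under the maximum of the Gauss norms. The stabilizer of $B_0$ is generated by $Z$ and the Iwahori subgroup $\{c\equiv0\bmod\pi\}$ of $GL_2(\cO_F)$, and by \eqref{action} it acts isometrically on $\cA(B_0)$. Translating, we obtain Banach spaces $\cA(B)\subset V$ for all the balls $B$, which are permuted isometrically by $G$. We shall need two facts, both clear for $B=B_0$.
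\begin{itemize}
\item If $C$ is a child of $B$, then $\phi\mapsto\phi1_C$ is a compact operator $\cA(B)\to\cA(C)$. Indeed, it restricts power series to smaller polydisks.
\item (Identity principle.) Let $C$ be a descendant of $B$ in the $\nu$th generation. If $\phi\in\cA(B)$ vanishes near one point of $C$, it vanishes on $C$.
\end{itemize}
Let $\cX=\bigoplus_B\cA(B)$, and let $X$ be its completion in the sup norm. Define a bounded $G$-equivariant operator $S$ on $\cX$ and on $X$ by
\[
(Sw)_C=\sum_{B\text{ a parent of }C}w_B1_C.
\]

\begin{lemma}\label{pres}
The sequence $0\to\cX\xrightarrow{1-S}\cX\to V\to0$, in which the last map is $w\mapsto\sum w_B$, is exact.
\end{lemma}

\begin{proof}
If $0\neq w\in\cX$, then $(1-S)w$ and $w$ agree at a maximal ball in the support of $w$. This gives the injectivity. Any $\phi\in V$ restricts to an element of $\cA(B)$ on each ball $B$ of a fine enough partition of $\mathbb{P}^1(F)$. This gives the surjectivity. Finally, $S$ does not change $\sum w_B$, and modulo $(1-S)\cX$ we may replace any $w_B$ by its restrictions to the children of $B$. We may thus move $w$ to a single fine partition, and there $\sum w_B=0$ forces $w=0$.
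\end{proof}

\subsection{The role of Emerton's inequalities}

\begin{proposition}\label{notinv}
Assume that $|\lambda|\le1$ and, if $\eta$ is dominant, that $|\mu|\le1$. Then $1-S$ is not bijective on $X$.
\end{proposition}

\begin{proof}
Suppose it is. Let $v\in\cX$ have the single non-zero component $v_{B_0}=1_{\cO_F}$, and let $w\in X$ be the solution of
\begin{equation}\label{green}
w=Sw+v.
\end{equation}
As $v$ is fixed by $N_0$ and the solution is unique, $w$ is fixed by $N_0$. Each $w_B$ is then fixed by an open subgroup of $N_0$, so it is a locally constant function on $F$.

We first show that every $w_B$ vanishes near $\infty$. By \S3.1 we may assume that $\eta$ is dominant. For an affine ball $C$ put $c_C=c(w_{C^c})$. Equation \eqref{green} at $C^c$ shows that $c_C$ is the sum of the $c_{C'}$ over the children $C'$ of $C$. By \eqref{germ} and the $N_0$-invariance of $w$, $c_{C+b}=c_C$ for $b\in\cO_F$. Hence, if $C=a+\pi^j\cO_F$ and $j\ge0$,
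\[
c_{a+\cO_F}=q^jc_C.
\]
The element $n(-a)t^j$ maps $\cA(B_0^c)$ isometrically onto $\cA(C^c)$. If $\gamma_0$ is the norm of the form $c$ on $\cA(B_0^c)$, then \eqref{germ} gives $|c_C|\le\gamma_0|q^{-1}\mu|^j\|w_{C^c}\|$, and therefore
\[
|c_{a+\cO_F}|\le\gamma_0|\mu|^j\|w_{C^c}\|.
\]
The right side tends to 0 as $j\to\infty$. Thus $c_C=0$ for all the balls of radius at most 1, and by additivity for all the affine balls.

Now let $B$ contain $\infty$. So do all its ancestors. Iterating \eqref{green} we write $w_B$ as a sum of terms $w_{B'}1_B$, where $B'$ is an ancestor in the $\nu$th generation. By the identity principle each term is 0. Hence $w_B=0$.

For an affine ball $C$, equation \eqref{green} therefore reads $w_C=w_{C^+}1_C+v_C$. Put $w'_C=w_C-1_C$ if $C\subset\cO_F$, and $w'_C=w_C$ otherwise. Then $w'_C=w'_{C^+}1_C$ for all $C$, so there is one locally constant function $\phi$ on $F$ with $w'_C=\phi1_C$. Every affine ball is a descendant in the $\nu$th generation of another, so by the identity principle $\phi$ is equal to a constant $\alpha$. For $j\ge0$ we get
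\[
w_C=(\alpha+1)1_C\ \text{ if }C=\pi^j\cO_F,\qquad w_C=\alpha1_C\ \text{ if }C=\pi^{-1}+\pi^j\cO_F.
\]
But $1_{a+\pi^j\cO_F}=\lambda^{-j}n(-a)t^j1_{\cO_F}$ has norm $|\lambda|^{-j}\ge1$ in $\cA(a+\pi^j\cO_F)$. Since $\|w_C\|\to0$, we must have $\alpha+1=\alpha=0$, which is absurd.
\end{proof}

\subsection{Conclusion of the proof in the irreducible case}

\begin{lemma}\label{matrix}
Let $V$ be of type (a) or (b), with a unitary central character, and let $\Gamma$ be an arithmetic group. There exist an $e\times e'$ matrix $M$ over $A$, and for every $v\in V$ a column $M_v\in A^e$, with the following properties.

(i) For unitary $\Gamma$-modules $W$ there are isomorphisms, natural in $W$,
\[
H_1(\Gamma,V\otimes W)\simeq\ker M(W),\qquad H_0(\Gamma,V\otimes W)\simeq\operatorname{coker}M(W).
\]
The second takes the class of $v\otimes w$ to the class of $M_v(W)w$.

(ii) In type (b), $e>e'$. In type (a), $e=e'$, and if $M\in GL_e(A)$ then $1-S$ is bijective on $X$.
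\end{lemma}

\begin{proof}
In each case we find an exact sequence of $\Gamma$-modules
\[
0\to E[\Gamma]\otimes H'\xrightarrow{\ T\ }E[\Gamma]\otimes H\to V\to0,\qquad T(\gamma\otimes h)=\sum_\delta\gamma\delta^{-1}\otimes T_\delta h,
\]
where $\delta$ runs over a finite subset of $\Gamma$. The homology of $V\otimes W$ is then the kernel and the cokernel of $T_W=\sum T_\delta\otimes\delta:H'\otimes W\to H\otimes W$. If $v$ is the image of $\sum\gamma\otimes h_\gamma$, the class of $v\otimes w$ is that of $\sum h_\gamma\otimes\gamma^{-1}w$.

If $\vartheta$ is supercuspidal, $V$ is a free $E[\Gamma]$-module of finite rank, and we take $H'=0$. If $\vartheta$ is Steinberg, we tensor with $\tau$ the standard exact sequence
\[
0\to\bigoplus_{\text{vertices}}E\to\bigoplus_{\text{edges}}E\to\vartheta\to0.
\]
The quotient of the tree by $\Gamma$ is a $(q+1)$-regular graph, so it has more edges than vertices. In both cases $\dim H'<\dim H<\infty$, and $M$ is the matrix of $T$.

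In type (a) we use Lemma \ref{pres}. Here $H'=H$ is the sum of the $\cA(B)$ over representatives for the $\Gamma$-orbits of balls, $T=1-S$, and the $S_\delta$ are compact. Fix an orthonormal basis of $H$. Write $H=H_{tail}\oplus E^e$, where $E^e$ is spanned by the first $e$ basis vectors and $H_{tail}$ by the others. For large $e$, the projection of every $S_\delta$ to $H_{tail}$ has norm less than 1. In the corresponding block decomposition
\[
T=\begin{pmatrix}T_{11}&T_{12}\\T_{21}&T_{22}\end{pmatrix}
\]
the block $T_{11}$ is inverted by a geometric series, which is a convergent sum of operators tensored with elements of $\Gamma$. Put $M=T_{22}-T_{21}T_{11}^{-1}T_{12}\in M_e(A)$. Let $\Gamma$ act isometrically on a Banach space $Y$. Block elimination identifies the kernel and the cokernel of $T_Y$ on $H\hat\otimes Y$ with those of $M(Y)$, the class of $(y_1,y_2)$ going to that of $y_2-T_{21}T_{11}^{-1}y_1$. This proves (i). For $Y=c_0(\Gamma)$ with the right regular action, $T_Y$ is the operator $1-S$ on $X$. This proves (ii).
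\end{proof}

\begin{corollary}\label{irred}
If $V$ is of type (a) or (b) and satisfies condition (3) of Theorem \ref{main}, then $H_0(\Gamma,V\otimes W)\ne0$ for some unitary $\Gamma$-module $W$.
\end{corollary}

\begin{proof}
In type (b) any $W\neq0$ will do. In type (a), if there were no such $W$, every $M(W)$ would be invertible. By Proposition \ref{invert} and Lemma \ref{matrix}(ii), $1-S$ would be bijective on $X$, contrary to Proposition \ref{notinv}.
\end{proof}

In view of Lemma \ref{cont}, this proves Theorem \ref{precise} when $V$ is irreducible.

\section{The reducible case}

\subsection{Minimal modules}

In this subsection and the next, $V$ is of type (a) or (b), with a unitary central character. It need not satisfy Emerton's condition. Write $h_i(\Gamma,W)=\dim H_i(\Gamma,V\otimes W)$. By Lemma \ref{matrix},
\begin{equation}\label{euler}
h_1(\Gamma,W)\le h_0(\Gamma,W)<\infty.
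\end{equation}
By Corollary \ref{rank}, the least value of $h_1(\Gamma,W)/m$ on $\cR_m$ is an integer. The ratio $h_1(\Gamma,W)/\dim W$ therefore attains a minimum $\beta_\Gamma$ over all the non-zero unitary $\Gamma$-modules. Call $W$ \emph{$\Gamma$-minimal} if it attains this minimum. Direct sums of $\Gamma$-minimal modules are $\Gamma$-minimal, and for $m$ sufficiently divisible the $\Gamma$-minimal modules are dense in $\cR_m$.

\begin{lemma}\label{index}
Let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$.

(i) If $W'$ is $\Gamma'$-minimal, so is $Ind_{\Gamma'}^\Gamma W'$. For $m$ sufficiently divisible, the $\Gamma$-modules which are $\Gamma'$-minimal are dense in $\cR_m$.

(ii) A unitary $\Gamma$-module which is $\Gamma'$-minimal is $\Gamma$-minimal.
\end{lemma}

\begin{proof}
Write $E[\Gamma/\Gamma']=E\oplus\Theta$. For a unitary $\Gamma$-module $W$, Shapiro's lemma gives
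\begin{equation}\label{shapiro}
h_1(\Gamma',W)=h_1(\Gamma,W)+h_1(\Gamma,W\otimes\Theta).
\end{equation}
As a function of $W$, each term on the right is the nullity of a fixed matrix over $A$ evaluated on $W$, so Corollary \ref{rank} applies to it.

(i) The restriction of $Ind\,W'$ to $\Gamma'$ is a sum of $\Gamma$-conjugates of $W'$. These are $\Gamma'$-minimal because $\Gamma$ acts on $V$. The density now follows from Corollary \ref{rank}.

(ii) Replacing $W$ by a multiple, we may assume that it lies in an $\cR_m$ in which the $\Gamma$-minimal modules are dense. Near $W$, neither term on the right of \eqref{shapiro} can increase, and their sum cannot decrease. Hence $h_1(\Gamma,\cdot)$ is constant on a neighborhood of $W$. This neighborhood contains a $\Gamma$-minimal module.
\end{proof}

Let $\cK(\Gamma)\subset V$ be the common kernel of all the $\Gamma$-homomorphisms $V\to W^*$, for all the $\Gamma$-minimal $W$. Equivalently, $v\in\cK(\Gamma)$ if $v\otimes W$ maps to 0 in $H_0(\Gamma,V\otimes W)$ for all these $W$. By Lemma \ref{cont}, $\cK(\Gamma)$ is closed.

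\begin{lemma}\label{stable}
The subspace $\cK(\Gamma)$ is stable under $G$.
\end{lemma}

\begin{proof}
We claim that $\cK(\Gamma)$ does not depend on the arithmetic group $\Gamma$. Granting this, $a\cK(\Gamma)=\cK(a\Gamma a^{-1})=\cK(\Gamma)$ for $a\in\mathcal{Q}^\times$, and the lemma follows from the density of $\mathcal{Q}^\times$. Passing to intersections and normal cores, it is enough to compare $\Gamma$ with a normal subgroup $\Gamma'$ of finite index.

Let $v\in\cK(\Gamma)$, and let $W'$ be $\Gamma'$-minimal. Then $W=Ind\,W'$ is $\Gamma$-minimal by Lemma \ref{index}. The inclusion $W'\subset W$ induces an isomorphism $H_0(\Gamma',V\otimes W')\simeq H_0(\Gamma,V\otimes W)$. Hence $v\otimes W'$ maps to 0, and $v\in\cK(\Gamma')$.

Conversely, let $v\in\cK(\Gamma')$, and let $W$ be $\Gamma$-minimal. After replacing $W$ by a multiple, it is a limit in $\cR_m$ of $\Gamma'$-minimal modules $W_j$, and these are $\Gamma$-minimal. The space $v\otimes W_j$ maps to 0 in the $\Gamma'$-coinvariants, hence also in the $\Gamma$-coinvariants. In the notation of Lemma \ref{matrix}, the augmented matrix $(M\,|\,M_v)$ thus satisfies
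\[
\operatorname{rank}(M\,|\,M_v)(W_j)=\operatorname{rank}M(W_j)=\operatorname{rank}M(W).
\]
By semicontinuity, $\operatorname{rank}(M\,|\,M_v)(W)\le\operatorname{rank}M(W)$. This means that $v\otimes W$ maps to 0, so $v\in\cK(\Gamma)$.
\end{proof}

\subsection{Generic vanishing of the first homology}

\begin{lemma}\label{cycles}
Let $W$ be $\Gamma$-minimal, and let $y=(y_i)\in(V\otimes W)^r$ lie in the kernel of \eqref{bar}. Then $y_i\in\cK(\Gamma)\otimes W$ for every $i$.
\end{lemma}

\begin{proof}
Let $W'$ be $\Gamma$-minimal, and let $\xi_1,\dots,\xi_r:W\to W'$ be arbitrary linear maps. Since $\Gamma$ is free, the formula
\[
s_i(w',w)=(s_i(w'+\xi_iw),s_iw)
\]
defines an extension $0\to W'\to\tilde W\to W\to0$. It is unitary, as one sees by rescaling the lattice in $W'$. In the exact sequence
\[
0\to H_1(\Gamma,V\otimes W')\to H_1(\Gamma,V\otimes\tilde W)\to H_1(\Gamma,V\otimes W)\xrightarrow{\partial}H_0(\Gamma,V\otimes W')
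\]
we have $h_1(\Gamma,\tilde W)\ge\beta_\Gamma\dim\tilde W=h_1(\Gamma,W')+h_1(\Gamma,W)$. Therefore $\partial=0$. On the other hand, $\partial y$ is the class of $\sum(1\otimes\xi_i)y_i$. Fix $i$, take $\xi_i(w)=w^*(w)w'$ with $w^*\in W^*$ and $w'\in W'$, and let the other $\xi$'s vanish. We find that the vector $v=(1\otimes w^*)y_i\in V$ is such that $v\otimes w'$ maps to 0 in $H_0(\Gamma,V\otimes W')$. As $W'$ and $w'$ are arbitrary, $v\in\cK(\Gamma)$.
\end{proof}

\begin{proposition}\label{vanish}
If $m$ is sufficiently divisible, then $H_1(\Gamma,V\otimes W)=0$ for all $W$ in a dense open subset of $\cR_m$.
\end{proposition}

\begin{proof}
It is enough to show that $h_1(\Gamma,W)=0$ for $\Gamma$-minimal $W$. By Lemma \ref{stable} and the irreducibility of $V$, $\cK(\Gamma)$ is $0$ or $V$. In the first case we apply Lemma \ref{cycles}. In the second case $h_0(\Gamma,W)=0$, and we apply \eqref{euler}.
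\end{proof}

\subsection{Conclusion of the proof in the reducible case}

Let $V_1\subset V$ be as in Theorem \ref{precise}, and put $Q=V/V_1$. By Corollary \ref{irred} there is a point $\rho\in\cR_m$, with underlying module $W_1$, such that $H_0(\Gamma,V_1\otimes W_1)\ne0$. Replacing $W_1$ by a multiple, we may assume that Proposition \ref{vanish} holds in dimension $m$ for all the constituents of $Q$. We can then find $\rho'\in\cR_m$, congruent to $\rho$ modulo $\varpi$, which makes the first homology of all these constituents vanish. Join the two points by the family
\[
\rho_u(s_i)=(1-u)\rho(s_i)+u\rho'(s_i)\in GL_m(\cO\langle u\rangle).
\]
For $j\ge1$, let $W_j=(E[u]/u^j)^m$, with $\Gamma$ acting through $\rho_u$. These are unitary $\Gamma$-modules. They form an inverse system with surjective transition maps, whose first term is $W_1$.

Let $Q'$ be a constituent of $Q$, and $M$ its matrix. The matrix $M(\rho_u)$ over $E\langle u\rangle$ is injective at $u=1$, so it has a non-zero minor of maximal size, and is injective over $E[[u]]$. Let $u^d$ be its largest elementary divisor there. Then the map
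\[
H_1(\Gamma,Q'\otimes W_{j+d})\to H_1(\Gamma,Q'\otimes W_j)
\]
is zero for every $j$. By the long exact sequence of homology, this property passes to extensions, with the sum of the corresponding $d$'s. It follows that for some $j$ the left vertical arrow in the following commutative diagram is zero:
\[
\begin{array}{ccccc}
H_1(\Gamma,Q\otimes W_j)&\longrightarrow&H_0(\Gamma,V_1\otimes W_j)&\longrightarrow&H_0(\Gamma,V\otimes W_j)\\
\big\downarrow&&\big\downarrow\\
H_1(\Gamma,Q\otimes W_1)&\longrightarrow&H_0(\Gamma,V_1\otimes W_1).
\end{array}
\]
The middle vertical arrow is surjective, and its target is non-zero. So the first arrow in the top row is not surjective, and by exactness the second one is not zero. Dually, there is a $\Gamma$-homomorphism $\ell:V\to W_j^*$ which is non-zero on $V_1$. The space $H_0(\Gamma,V\otimes W_j)$ is finite dimensional, since this holds for each constituent of $V$. By Lemma \ref{cont}, $\ell$ is continuous. This completes the proof of Theorem \ref{precise}, and of Theorem \ref{main}.

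\section{The representation $\Pi(D)$}

We deduce Corollary \ref{PiD}. After a twist, the filtration of $D$ at $\sigma\in\Sigma$ jumps at $0$ and at $k_\sigma+1$, where $k_\sigma\ge0$. Let $\lambda\neq\mu$ be the eigenvalues of the linearized Frobenius. Let $J_\lambda$ (resp. $J_\mu$) be the set of $\sigma$ at which the Hodge line is the eigenline of $\lambda$ (resp. $\mu$). Put $\pi_J=\prod_{\sigma\in J}\sigma(\pi)^{k_\sigma+1}$. Then $D$ is weakly admissible if and only if
\begin{equation}\label{wa}
|\lambda\mu|=|\pi_\Sigma|,\qquad|\lambda|\le|\pi_{J_\lambda}|,\qquad|\mu|\le|\pi_{J_\mu}|.
\end{equation}

The locally algebraic representation attached to $D$ is irreducible. It can be written as $V(\chi,\eta)$, with weights $k_\sigma$ and invariants $(\lambda,\mu)$, and also as $V(\tilde\chi,\tilde\eta)$, with $\lambda$ and $\mu$ interchanged. For $J\subset\Sigma$ put
\[
V_J=V\Big(\chi\prod_{\sigma\in J}\sigma^{k_\sigma+1},\ \eta\prod_{\sigma\in J}\sigma^{-2k_\sigma-2}\Big),
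\]
and define $\tilde V_J$ similarly. We need only the following features of Breuil's construction ([Br12]; see also the introduction of [Di16]). The representation $\Pi(D)$ is admissible of finite length and has a central character. Its constituents are among the $V_J$ and the $\tilde V_J$. Its irreducible subrepresentations are the $V_J$ with $J\subset J_\lambda$ and the $\tilde V_J$ with $J\subset J_\mu$.

The central character takes at $\pi$ a value of absolute value $|\lambda\mu/\pi_\Sigma|$. The first invariant of $V_J$ is $\lambda/\pi_J$, and that of $\tilde V_J$ is $\mu/\pi_J$. Condition (3) of Theorem \ref{main} is therefore precisely \eqref{wa}, and the corollary follows.

\bigskip

\noindent\textbf{References}
\medskip

\begingroup\small\parindent0pt\parskip3pt

[A17] E. Assaf: \emph{Existence of invariant norms in $p$-adic representations of $GL_2(F)$ of large weights}, arXiv:1711.06314.

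[AKdS13] E. Assaf, D. Kazhdan, E. de Shalit: \emph{Kirillov models and the Breuil-Schneider conjecture for $GL_2(F)$}, arXiv:1302.3060.

[BB10] L. Berger, C. Breuil: \emph{Sur quelques repr\'esentations potentiellement cristallines de $GL_2(\Qp)$}, Ast\'erisque \textbf{330} (2010).

[Br12] C. Breuil: \emph{Remarks on some locally $\Qp$-analytic representations of $GL_2(F)$ in the crystalline case}, LMS Lecture Note Ser. \textbf{393} (2012), 212--238.

[BS07] C. Breuil, P. Schneider: \emph{First steps towards $p$-adic Langlands functoriality}, J. Reine Angew. Math. \textbf{610} (2007), 149--180.

[BH06] C. Bushnell, G. Henniart: \emph{The Local Langlands Conjecture for $GL(2)$}, Springer, 2006.

[CEGGPS16] A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v{s}k\={u}nas, S. W. Shin: \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. \textbf{4} (2016).

[C10] P. Colmez: \emph{La s\'erie principale unitaire de $GL_2(\Qp)$}, Ast\'erisque \textbf{330} (2010).

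[CB96] W. Crawley-Boevey: \emph{On homomorphisms from a fixed representation to a general representation of a quiver}, Trans. AMS \textbf{348} (1996).

[dI11] M. de Ieso: \emph{Sur certains compl\'et\'es unitaires universels explicites pour $GL_2(F)$}, arXiv:1111.1016.

[dI13] M. de Ieso: \emph{Existence de normes invariantes pour $GL_2$}, J. Number Theory \textbf{133} (2013).

[Di16] Y. Ding: \emph{Companion points and locally analytic socle for $GL_2(L)$}, arXiv:1602.08859.

[E05] M. Emerton: \emph{$p$-adic $L$-functions and unitary completions of representations of $p$-adic reductive groups}, Duke Math. J. \textbf{130} (2005).

[GP26] E. Ghate, S. Pandey: \emph{Reductions of $GL_2(\mathbb{Q}_{p^f})$-Banach spaces of slopes in $(0,1)$}, arXiv:2605.02654.

[H49] M. Hall: \emph{Coset representations in free groups}, Trans. AMS \textbf{67} (1949).

[IQS17] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam: \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, Comput. Complexity \textbf{26} (2017).

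[KdS12] D. Kazhdan, E. de Shalit: \emph{Kirillov models and integral structures in $p$-adic smooth representations of $GL_2(F)$}, J. Algebra \textbf{353} (2012), 212--223.

[KS12] J. Kohlhaase, B. Schraen: \emph{Homological vanishing theorems for locally analytic representations}, Math. Ann. \textbf{353} (2012).

[P10] V. Pa\v{s}k\={u}nas: \emph{Admissible unitary completions of locally $\Qp$-rational representations of $GL_2(F)$}, Represent. Theory \textbf{14} (2010).

[Py18] A. Pyvovarov: \emph{On the Breuil-Schneider conjecture: generic case}, arXiv:1803.01610.

[S02] P. Schneider: \emph{Nonarchimedean Functional Analysis}, Springer, 2002.

[Sc10] B. Schraen: \emph{Repr\'esentations $p$-adiques de $GL_2(L)$ et cat\'egories d\'eriv\'ees}, Israel J. Math. \textbf{176} (2010).

[Se80] J.-P. Serre: \emph{Trees}, Springer, 1980.

[So13] C. Sorensen: \emph{A proof of the Breuil-Schneider conjecture in the indecomposable case}, Ann. of Math. \textbf{177} (2013).

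[V08] M.-F. Vign\'eras: \emph{A criterion for integral structures and coefficient systems on the tree of $PGL(2,F)$}, Pure Appl. Math. Q. \textbf{4} (2008), 1291--1316.

\endgroup
\end{document}
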